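\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[Exceptional shifts]{Exceptional shifts in inhomogeneous Diophantine approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
For $\psi:\N\to[0,\infty)$ and $\gamma\in\R$, let $W(\psi,\gamma)$ be the set of $x$ for which
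\begin{equation*}
 |qx-a-\gamma|<\psi(q)
\end{equation*}
has infinitely many solutions $(a,q)\in\Z\times\N$. We prove that a countable set $E$ equals
$\{\gamma: W(\psi,\gamma)\text{ is null}\}$ for some $\psi$ if and only if $E$ is invariant under the
rational affine group. If $a$ and $q$ are required to be coprime, the condition is that $0\notin E$ and
that $E$ is invariant under rational dilations. In both settings the measure can be made full at every
shift outside $E$. It follows that Catlin's criterion is valid for rational shifts, and fails in both
directions for every irrational shift.
\end{abstract}
\maketitle

\section{Introduction}

Let $\psi:\N\to[0,\infty)$ and $\gamma\in\R$. Denote by $W(\psi,\gamma)$ the set of $x\in\T=\R/\Z$ for which
\begin{equation}\label{basic}
 |qx-a-\gamma|<\psi(q)
\end{equation}
has infinitely many solutions $(a,q)\in\Z\times\N$, and by $W'(\psi,\gamma)$ the set of $x$ for which it has
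infinitely many coprime solutions. We study how the Lebesgue measure of these sets depends on the shift
$\gamma$, through the exceptional sets
\begin{equation*}
 \cN(\psi)=\{\gamma\in\R:|W(\psi,\gamma)|=0\},\qquad \cN'(\psi)=\{\gamma\in\R:|W'(\psi,\gamma)|=0\}.
\end{equation*}

For non-increasing $\psi$, Sz\"usz \cite{Sz} showed that $|W(\psi,\gamma)|$ is $0$ or $1$ according as
$\sum\psi(q)$ converges or diverges. So $\cN(\psi)$ is $\R$ or empty. Without monotonicity the picture
changes. Duffin and Schaeffer \cite{DS} found $\psi$ with $\sum\psi(q)=\infty$ and $0\in\cN(\psi)$, and
Ram\'irez \cite{Ra} did the same with any countable set of shifts in place of $0$.

Ram\'irez also considered the problem of prescribing both kinds of behavior. Given $Y,Z\subset\R$, is there
a function $\psi$ such that
\begin{equation}\label{prescribe}
 |W(\psi,y)|=0\ \text{ for all }y\in Y,\qquad |W(\psi,z)|=1\ \text{ for all }z\in Z\,?
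\end{equation}
Assuming a conjecture related to covering systems, he obtained a positive answer when $Y$ and $Z$ are
countable and
\begin{equation}\label{span}
 Z\cap\operatorname{span}_\Q(\{1\}\cup Y)=\emptyset .
\end{equation}
Hesseling and Ram\'irez \cite{HR} recently proved this unconditionally. To our knowledge theirs is the
strongest result on the problem. It leaves open every case with a rational dependence, such as
$Y=\{\sqrt2,\sqrt3\}$ and $Z=\{\sqrt2+\sqrt3\}$. It also never allows $0\in Z$, so it does not decide whether
homogeneous approximation almost everywhere forces inhomogeneous approximation.

Our first result determines the obstruction, and with it all countable exceptional sets. Let $G$ be the
group of maps $\gamma\mapsto r\gamma+s$ with $r\in\Q^\times$ and $s\in\Q$.

\begin{theorem}\label{thmA}
\begin{itemize}
\item[(i)] For every $\psi:\N\to[0,\infty)$, the set $\cN(\psi)$ is $G$-invariant.
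\item[(ii)] For every countable $G$-invariant set $E\subset\R$, there exists $\psi:\N\to[0,\frac12]$ such that
$|W(\psi,\gamma)|=0$ for all $\gamma\in E$ and $|W(\psi,\gamma)|=1$ for all $\gamma\in\R\setminus E$.
\end{itemize}
\end{theorem}

\begin{remark}
Thus, for countable $Y$ and an arbitrary set $Z\subset\R$, problem \eqref{prescribe} has a solution if and
only if $Z\cap(\Q^\times Y+\Q)=\emptyset$. This is the sharp form of \eqref{span}.
\end{remark}

For $\gamma=0$ the measure is known for every $\psi$. Koukoulopoulos and Maynard \cite[Theorem 2]{KM} proved
Catlin's conjecture that $|W(\psi,0)|$ is $0$ or $1$ according as
\begin{equation*}
 \cC(\psi)=\sum_{q\geq1}\varphi(q)\sup_{n\geq1}\frac{\psi(nq)}{nq}
\end{equation*}
is finite or infinite. It has been unclear what becomes of this statement for $\gamma\neq0$; see
\cite[\S2.7]{Ra2}. Theorem \ref{thmA} shows exactly where it remains true.

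\begin{corollary}\label{corC}
If $\gamma$ is rational, then for every $\psi$ the measure $|W(\psi,\gamma)|$ is $0$ or $1$ according as
$\cC(\psi)$ is finite or infinite. If $\gamma$ is irrational, then there exist $\psi_1$ and $\psi_2$ with
\begin{equation*}
 \cC(\psi_1)=\infty,\quad |W(\psi_1,\gamma)|=0,\qquad\qquad \cC(\psi_2)<\infty,\quad |W(\psi_2,\gamma)|=1.
\end{equation*}
\end{corollary}

The existence of $\psi_2$ already follows from \cite{HR}. The existence of $\psi_1$ should be compared with
the weak inhomogeneous Duffin--Schaeffer conjecture, which states that
\begin{equation}\label{DSsum}
 \sum_{q\geq1}\frac{\varphi(q)\psi(q)}{q}=\infty
\end{equation}
implies $|W(\psi,\gamma)|=1$. That conjecture was proved for rational $\gamma$ in \cite{BHV}, and a proof for
all $\gamma$ has been announced in \cite{OAI}. By Corollary \ref{corC}, there is no irrational shift for
which \eqref{DSsum} can be weakened to $\cC(\psi)=\infty$.

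We turn to coprime solutions. By \cite[Theorem 1]{KM}, condition \eqref{DSsum} implies $|W'(\psi,0)|=1$. The
inhomogeneous Duffin--Schaeffer conjecture predicted the same for every shift. He and Liao \cite{HL}
disproved it for each non-zero rational shift and for each shift in a residual set, with $\psi$ depending
on the shift. Counterexamples were found independently in \cite{HMP}, a manuscript that we have not seen.

Our second result determines the countable sets on which the conjecture can fail in this way. Let $G'$ be
the group of maps $\gamma\mapsto r\gamma$ with $r\in\Q^\times$.

\begin{theorem}\label{thmB}
\begin{itemize}
\item[(i)] For every $\psi:\N\to[0,\infty)$, the set $\cN'(\psi)$ is $G'$-invariant. If it contains $0$, then it
is all of $\R$.
\item[(ii)] For every countable $G'$-invariant set $E\subset\R\setminus\{0\}$, there exists
$\psi:\N\to[0,\frac12]$ satisfying \eqref{DSsum} such that $|W'(\psi,\gamma)|=0$ for all $\gamma\in E$ and
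$|W'(\psi,\gamma)|=1$ for all $\gamma\in\R\setminus E$.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item A theorem of Rogers says that the density of a finite union of residue classes $a_d+d\Z$ is smallest
when all $a_d=0$. Hesseling and Ram\'irez extended it to real residue classes thickened by a radius $2^{-k}$,
and asked whether it holds for every radius \cite[\S1.4]{HR}. Theorem \ref{thmR} below, which is the main step
in the construction of $\psi_1$, shows that it fails by an unbounded factor.
\item The set $\cN(\psi)$ can be uncountable while $\sum\psi(q)=\infty$; see \cite{CHPR}. Part (i) of each
theorem applies to uncountable exceptional sets, but we do not classify them.
\end{itemize}
\end{remark}

The constructions use only the Chinese remainder theorem, the central limit theorem and classical results on
the distribution of primes. The theorems of \cite{KM} are needed only for Corollary \ref{corC} and the last
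assertion of Theorem \ref{thmB}(i).

In \S2 we prove part (i) of both theorems. In \S3 we reduce part (ii) to a problem about finitely many shifts.
That problem is solved in \S4 for Theorem \ref{thmA}, and in \S5 for Theorem \ref{thmB}.

We write $|A|$ for the Lebesgue measure of $A\subset\T$, $(a,q)$ and $[a,q]$ for the greatest common divisor
and the least common multiple, $\varphi$ for Euler's function, and $e(t)=e^{2\pi it}$. The letters $p$ and
$\ell$ denote primes. The density of a periodic subset of $\Z$ or $\R$ is denoted by $\PP$. Set
\begin{align*}
 A(q,r,\gamma)&=\{x\in\T:|qx-a-\gamma|<r\text{ for some }a\in\Z\},\\
 A'(q,r,\gamma)&=\{x\in\T:|qx-a-\gamma|<r\text{ for some }a\in\Z\text{ with }(a,q)=1\}.
\end{align*}
A statement with a star, as in $A^*$, $W^*$ or $G^*$, is made in both settings: the star is either dropped
throughout or replaced by a prime throughout. Finally, let
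\begin{equation*}
 U^*(\psi,\gamma)=\bigcup_{q\geq1}A^*(q,\psi(q),\gamma).
\end{equation*}

\section{Invariance under rational maps}

The invariance of the exceptional sets comes from the following inequality.

\begin{theorem}\label{thminv}
For every $g\in G^*$ there is a constant $C_g$ such that
\begin{equation*}
 |U^*(\psi,g\gamma)|\leq C_g|U^*(\psi,\gamma)|
\end{equation*}
for all $\psi:\N\to[0,\infty)$ and all $\gamma\in\R$.
\end{theorem}

We need two standard facts. The first, also used in \cite{CHPR}, is that
\begin{equation}\label{dilate}
 |U^*(c\psi,\gamma)|\leq c\,|U^*(\psi,\gamma)|\qquad(c\geq1).
\end{equation}
This is trivial if $U^*(\psi,\gamma)=\T$. Otherwise the components of this open set are arcs, and their
concentric dilates by the factor $c$ cover $U^*(c\psi,\gamma)$. The second is the maximal inequality for
Riemann sums, which goes back to Jessen \cite{Je}.

\begin{lemma}\label{lemax}
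Let $B\subset\T$ be measurable, let $\delta>0$, and put
$M_k(x)=p^{-k}\#\{0\leq j<p^k:x+jp^{-k}\in B\}$. The set of $x$ such that $M_k(x)\geq\delta$ for some $k\geq0$
has measure at most $|B|/\delta$.
\end{lemma}
\begin{proof}
Fix $n$. Let $S_k$ be the set of $x$ for which $k$ is the largest index in $[0,n]$ with $M_k(x)\geq\delta$.
These sets are disjoint, and $S_k$ is invariant under translation by $p^{-k}$. Hence
$|B\cap S_k|=\int_{S_k}M_k\geq\delta|S_k|$. Sum over $k$ and let $n\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thminv}]
The maps $g$ for which the assertion holds are closed under composition. They include
$\gamma\mapsto-\gamma$, by the symmetry $x\mapsto-x$. In the unrestricted setting they also include
$\gamma\mapsto\gamma\pm1$. So it is enough to treat multiplication and division by a prime $p$.

Let $J_{q,a}\subset\T$ be the projection of the interval $\{x\in\R:|qx-a/p-\gamma|<\psi(q)\}$. Consider
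\begin{equation*}
 B_1=U^*(\psi,\gamma),\qquad B_2=\{x\in\T:px\in U^*(p\psi,p\gamma)\}.
\end{equation*}
In the unrestricted setting, $B_1$ is the union of the $J_{q,a}$ with $p\mid a$, and $B_2$ is the union of
all $J_{q,a}$. In the coprime setting, we add the condition $(a/p,q)=1$ for $B_1$ and the condition $(a,q)=1$
for $B_2$.

Let $J_{q,a}$ be an arc from either list, and write $q=p^kq_0$ with $p\nmid q_0$. In the coprime setting we
have $(a,q_0)=1$. Translation by $jp^{-k-1}$ takes $J_{q,a}$ to $J_{q,a+jq_0}$. As $j$ runs modulo $p^{k+1}$,
the number $a+jq_0$ runs through all residues modulo $p^{k+1}$ and stays fixed modulo $q_0$. Therefore the
proportion of $j$ for which the translated arc is in the list for $B_1$ is $1/p$ or $(p-1)/p^2$. For $B_2$ it
is $1$ or $1-1/p$. All these proportions are at least $1/(2p)$. Applying Lemma \ref{lemax} to $B_1$ and to
$B_2$, we obtain
\begin{equation*}
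 |B_1\cup B_2|\leq2p\min(|B_1|,|B_2|).
\end{equation*}
Since $x\mapsto px$ preserves measure, \eqref{dilate} shows that $|B_2|$ lies between $|U^*(\psi,p\gamma)|$ and
$p|U^*(\psi,p\gamma)|$. So each of $|U^*(\psi,\gamma)|$ and $|U^*(\psi,p\gamma)|$ is at most $2p^2$ times the other.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{thmA}(i) and \ref{thmB}(i)]
We have $|W^*(\psi,\gamma)|=\lim_{Q\to\infty}|U^*(\psi1_{[Q,\infty)},\gamma)|$. Thus Theorem \ref{thminv} gives
$|W^*(\psi,g\gamma)|\leq C_g|W^*(\psi,\gamma)|$, and the invariance follows. If $0\in\cN'(\psi)$, then the
series in \eqref{DSsum} converges by \cite[Theorem 1]{KM}. Since $|A'(q,r,\gamma)|\leq2r\varphi(q)/q$, the
Borel--Cantelli lemma then gives $\cN'(\psi)=\R$.
\end{proof}

\section{Reduction to finitely many shifts}

A \emph{block} is a finitely supported function $\psi:\N\to[0,\frac12]$. A \emph{period} of a block is a
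positive common multiple of the elements of its support. Note that
\begin{equation}\label{move}
 A^*(q,r,\gamma+t)=A^*(q,r,\gamma)+t/q.
\end{equation}
Hence, for a block of period $N$, the function $\gamma\mapsto|U^*(\psi,\gamma)|$ is continuous and
$N$-periodic. Taking the pointwise maximum of blocks corresponds to taking the union of the sets $U^*$.

Let $Y\subset\R$ be finite and non-empty. We say that $z$ can be \emph{separated} from $Y$ if for every
$\eps>0$ there is a block $\psi$ with
\begin{equation*}
 |U^*(\psi,y)|<\eps\,|U^*(\psi,z)|\qquad\text{for all }y\in Y.
\end{equation*}
By Theorem \ref{thminv}, this property does not change when $z$, or any element of $Y$, is replaced by another
point of its $G^*$-orbit. The aim of this section is the following theorem.

\begin{theorem}\label{thmred}
Let $E\subset\R$ be countable. Suppose that every $z\in\R\setminus E$ can be separated from every non-empty
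finite subset of $E$. Then there exists $\psi:\N\to[0,\frac12]$ such that $|W^*(\psi,\gamma)|=0$ for
$\gamma\in E$ and $|W^*(\psi,\gamma)|=1$ for $\gamma\in\R\setminus E$.
\end{theorem}

The difficulty is that countably many blocks have to serve uncountably many shifts $z$. We begin with two
operations on blocks.

\begin{lemma}\label{ledil}
Let $\psi$ be a block of period $N$ whose support has $s$ elements, and let $p\nmid N$. Define
$\psi^{[p]}(pq)=\psi(q)$, and $\psi^{[p]}=0$ off the multiples of $p$. Then for every $\gamma$ and every arc $I$,
\begin{equation*}
 |U^*(\psi^{[p]},\gamma)|\leq|U^*(\psi,\gamma)|,\qquad
 |I\cap U^*(\psi^{[p]},\gamma)|\geq|I|\,|U^*(\psi,\gamma)|-\frac{s+1}{p}.
\end{equation*}
\end{lemma}
\begin{proof}
The set $B=\{x:px\in U^*(\psi,\gamma)\}$ has period $1/p$ and measure $|U^*(\psi,\gamma)|$, so
$|I\cap B|\geq|I||B|-1/p$. In the unrestricted setting $B=U(\psi^{[p]},\gamma)$. In the coprime setting,
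$U'(\psi^{[p]},\gamma)$ is obtained by leaving out the arcs of $B$ whose numerator is divisible by $p$. For
each denominator these arcs have total measure at most $1/p$.
\end{proof}

\begin{corollary}\label{coramp}
If $z$ can be separated from $Y$, then for every $\eps>0$ there is a block $\psi$ with $|U^*(\psi,z)|>\frac12$
and $|U^*(\psi,y)|<\eps$ for all $y\in Y$.
\end{corollary}
\begin{proof}
Take a block $\psi_0$ with $|U^*(\psi_0,y)|<\eps\alpha/2$ on $Y$, where $\alpha=|U^*(\psi_0,z)|>0$. Put
$n=\lceil1/\alpha\rceil\leq2/\alpha$, and let $\psi$ be the maximum of $\psi_0^{[p_1]},\dots,\psi_0^{[p_n]}$. Then
$|U^*(\psi,y)|<\eps$ on $Y$. At the shift $z$, the part of $\T$ not covered by the first $i-1$ of these blocks
is a finite union of arcs and points. By Lemma \ref{ledil}, the $i$-th block covers a proportion at least
$\alpha-o(1)$ of it as $p_i\to\infty$. Since $(1-\alpha)^n\leq e^{-1}<\frac12$, it suffices to take the $p_i$
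successively large enough.
\end{proof}

The second operation replaces the shift $\gamma$ by its prime multiples. For the block supported at $q=1$ it
is the construction used in \cite{HR}, which descends from \cite{DS,Ra}.

\begin{lemma}\label{lelift}
Let $\cL$ be a finite set of primes not dividing $N$. For each $\ell\in\cL$ let $\psi_\ell$ be a block of period
$N$. There is a block $\Psi$ with the following properties. For $\gamma\in\R$, put
$g_\gamma=\sum_{\ell\in\cL}\ell^{-1}1_{U^*(\psi_\ell,\ell\gamma)}$. Then
\begin{itemize}
\item[(a)] $|U^*(\Psi,\gamma)|\leq|\bigcup_{\ell\in\cL}U^*(\psi_\ell,\ell\gamma)|$;
\item[(b)] if $\sum_{\ell\in\cL}1/\ell\leq\frac14$, then $|U^*(\Psi,\gamma)|\geq\frac12\int_\T g_\gamma$;
\item[(c)] in the unrestricted setting, $|U(\Psi,\gamma)|\geq\int_\T(1-\exp(-g_\gamma))$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $M=\prod_{\ell\in\cL}\ell$. The numbers $qM/\ell$ with $q\mid N$ and $\ell\in\cL$ are distinct. Define
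\begin{equation*}
 \Psi(qM/\ell)=\psi_\ell(q)/\ell,
\end{equation*}
and $\Psi=0$ elsewhere. Write $x=(t+n)/M$, where $t\in[0,1)$ and $n\in\{0,\dots,M-1\}$ are independent and
uniformly distributed. With $b=\ell a-qn$ we have
\begin{equation*}
 \frac{qM}{\ell}x-a-\gamma=\frac{qt-b-\ell\gamma}{\ell}.
\end{equation*}
Thus $x\in A(qM/\ell,\Psi(qM/\ell),\gamma)$ if and only if there is an integer $b$ with
\begin{equation}\label{lift1}
 |qt-b-\ell\gamma|<\psi_\ell(q)\quad\text{and}\quad\ell\mid b+qn.
\end{equation}
The condition $(a,qM/\ell)=1$ is equivalent to
\begin{equation}\label{lift2}
 (b,q)=1\quad\text{and}\quad\ell'\nmid b+qn\ \text{ for all }\ell'\in\cL\setminus\{\ell\}.
\end{equation}
Dropping the conditions that involve $n$ gives (a).

Now fix $t$, and let $\cL_t$ be the set of $\ell\in\cL$ with $t\in U^*(\psi_\ell,\ell\gamma)$. For each
$\ell\in\cL_t$ choose a numerator $b_\ell$ and a denominator $q_\ell$ witnessing this. Let $H_\ell$ be the event
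$\ell\mid b_\ell+q_\ell n$. Since $(q_\ell,M)=1$, these events are independent and have probabilities $1/\ell$.
Each of them implies $x\in U(\Psi,\gamma)$, by \eqref{lift1}. This gives (c).

For (b), intersect $H_\ell$ with the second condition in \eqref{lift2} for $(b_\ell,q_\ell)$, and with the
complements of all the other events $H_{\ell'}$. This excludes at most two classes of $n$ modulo each
$\ell'\neq\ell$. The resulting events are disjoint, and each implies $x\in U^*(\Psi,\gamma)$. The event attached
to $\ell$ has probability at least $\ell^{-1}\prod_{\ell'\neq\ell}(1-2/\ell')\geq1/(2\ell)$.
\end{proof}

Next we choose the primes $\ell$. Let $Q=(\log X)^{10}$. The estimates of Vinogradov and Siegel--Walfisz
\cite[\S3.1]{Va} show, uniformly in $\beta$, that $\sum_{p\leq X}e(p\beta)\log p=o(X)$ unless
$|\beta-a/q|\leq Q/X$ for a reduced fraction with $q\leq Q$. In that case the sum has modulus at most
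$X/\varphi(q)+o(X)$. The weights are harmless, since $\sum_{p\leq X}\log(X/p)=o(X)$. Given $\tau>0$, let
$F_\tau\subset\T$ be the finite set of reduced fractions $a/q$ with $\varphi(q)\leq1/\tau$. It follows that
\begin{equation}\label{vino}
 \limsup_{X\to\infty}\ \sup_{\beta\in C}\ \frac1{\pi(X)}\Big|\sum_{p\leq X}e(p\beta)\Big|\leq\tau
 \qquad\text{for every compact }C\subset\T\setminus F_\tau .
\end{equation}

We call a $\Q$-linear map $\Phi:\R\to\R$ \emph{normalized} if $\Phi(1)=1$. Only its restriction to a
finite-dimensional subspace will ever matter. The next lemma is a uniform version of the results of \cite{HR}
on primes in Bohr sets. We write $\cB(X)=\cB\cap[1,X]$.

\begin{lemma}\label{lebohr}
Let $\Phi$ be normalized, let $\Gamma\subset\R$ be finite, and let $N\in\N$ and $\rho>0$. There is a set of primes
$\cB$, of positive relative density, with the following properties.
\begin{itemize}
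\item[(a)] $\dist(\ell\gamma-\Phi(\gamma),N\Z)<\rho$ for all $\ell\in\cB$ and $\gamma\in\Gamma$.
\item[(b)] For every $\tau>0$ there is a finite set $F\subset\T$ such that, for every compact
$C\subset\T\setminus F$ and all sufficiently large $X$,
\begin{equation*}
 \sup_{\beta\in C}\Big|\sum_{\ell\in\cB(X)}e(\ell\beta)\Big|\leq\tau\,\#\cB(X).
\end{equation*}
\end{itemize}
\end{lemma}
\begin{proof}
Let $1,b_1,\dots,b_r$ be a basis of the $\Q$-span of $\{1\}\cup\Gamma$. Choose $B\in\N$ such that each
$\gamma\in\Gamma$ has the form $(n_0+\sum n_ib_i)/B$ with integers $n_i$. Put $\xi_i=b_i/(BN)$. Then
\begin{equation*}
 \frac{\ell\gamma-\Phi(\gamma)}{N}=n_0\frac{\ell-1}{BN}+\sum_{i=1}^rn_i\big(\ell\xi_i-\Phi(\xi_i)\big).
\end{equation*}
Let $\cB$ consist of the primes $\ell\equiv1\pmod{BN}$ for which $(\ell\xi_i)_i\in\T^r$ lies in a small box
centered at $(\Phi(\xi_i))_i$. Then (a) holds.

By \eqref{vino}, we have $\sum_{p\leq X}e(p\beta)=o(\pi(X))$ for irrational $\beta$. Together with the prime
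number theorem in progressions and Weyl's criterion, this shows that $(p\bmod BN,(p\xi_i)_i)$ is
equidistributed in $(\Z/BN\Z)^\times\times\T^r$. So $\cB$ has a relative density $\delta>0$.

Approximate the indicator of the box in $L^1(\T^r)$ by a trigonometric polynomial, and expand the congruence
condition in additive characters. By equidistribution we obtain a finite sum $h(n)=\sum_jc_je(n\beta_j)$ with
\begin{equation*}
 \limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\leq X}|1_\cB(p)-h(p)|<\frac{\delta\tau}{3}.
\end{equation*}
Choose $\tau'>0$ with $\tau'\sum|c_j|<\delta\tau/3$. By \eqref{vino}, property (b) holds with
$F=\bigcup_j(F_{\tau'}-\beta_j)$.
\end{proof}

Combining the last two lemmas, we can move finitely many shifts by normalized maps.

\begin{lemma}\label{letrans}
Let $\psi_1,\dots,\psi_n$ be blocks, let $\Phi_1,\dots,\Phi_n$ be normalized, and put
\begin{equation*}
 V(\gamma)=\bigcup_{i=1}^nU^*(\psi_i,\Phi_i(\gamma)).
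\end{equation*}
In the coprime setting assume that $n=1$. Then for every finite $\Gamma\subset\R$ and every $\eta>0$, there is a
block $\Psi$ such that
\begin{equation*}
 \tfrac1{10}|V(\gamma)|-\eta\leq|U^*(\Psi,\gamma)|\leq|V(\gamma)|+\eta\qquad\text{for all }\gamma\in\Gamma.
\end{equation*}
\end{lemma}
\begin{proof}
The set $V(\gamma)$ is given as a union of finitely many arcs. Let $V^+(\gamma)$ and $V^-(\gamma)$ be obtained by
increasing and decreasing the radius of each arc by $\rho$. Choose $\rho>0$ so small that both measures are
within $\eta$ of $|V(\gamma)|$ for all $\gamma\in\Gamma$.

Let $N$ be a common period of the $\psi_i$, and let $\cB_i$ be given by Lemma \ref{lebohr} for $\Phi_i$. Take
disjoint finite sets $\cL_i\subset\cB_i$ of primes not dividing $N$, and apply Lemma \ref{lelift} with the block
$\psi_i$ attached to each $\ell\in\cL_i$. By \eqref{move}, for $\ell\in\cL_i$ and $\gamma\in\Gamma$, the arcs of
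$U^*(\psi_i,\ell\gamma)$ are those of $U^*(\psi_i,\Phi_i(\gamma))$, each moved by less than $\rho$. Hence
\begin{equation}\label{upper}
 |U^*(\Psi,\gamma)|\leq|V^+(\gamma)|
\end{equation}
for every choice of the sets $\cL_i$. Also $g_\gamma\geq\min_i\sum_{\ell\in\cL_i}1/\ell$ on $V^-(\gamma)$.

The sum of $1/\ell$ over each $\cB_i$ diverges. In the unrestricted setting, arrange that
$\sum_{\ell\in\cL_i}1/\ell\geq1$ for all $i$ and use Lemma \ref{lelift}(c). In the coprime setting, arrange that
$\sum_{\ell\in\cL_1}1/\ell\in[\frac15,\frac14]$ and use Lemma \ref{lelift}(b). In both cases
$|U^*(\Psi,\gamma)|\geq\frac1{10}|V^-(\gamma)|$.
\end{proof}

The same construction turns a block that is large at one shift into a block that is large at nearly all shifts.
It is essential that the set $\Delta$ below does not depend on $K$.

\begin{lemma}\label{leunif}
Suppose that some $z_0$ can be separated from $Y$, and let $\eps>0$. There is a set $\Delta\subset\R$, finite in
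every bounded interval, with the following property. For every compact $K\subset\R\setminus\Delta$ there is a
block $\Psi$ with
\begin{equation*}
 |U^*(\Psi,y)|<\eps\ \text{ for all }y\in Y,\qquad|U^*(\Psi,z)|>\tfrac1{50}\ \text{ for all }z\in K.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\psi$ be given by Corollary \ref{coramp} for $z_0$, let $N$ be a period of $\psi$, and put
$f(\gamma)=|U^*(\psi,\gamma)|$. We first bound the mean of $f$, by the doubly metric argument of Cassels
\cite[Chapter VII]{Ca}. Let $(x,\gamma)$ be uniform on $\T\times(\R/N\Z)$. For $q\mid N$, the event
$x\in A^*(q,\psi(q),\gamma)$ depends only on $x-\gamma/q\in\T$. For distinct divisors $q,q'$ of $N$, the map
$(x,\gamma)\mapsto(x-\gamma/q,x-\gamma/q')$ is a continuous homomorphism onto $\T^2$. So these events are pairwise
independent. By \eqref{move}, their probabilities have sum $\sigma\geq f(z_0)>\frac12$. The Cauchy--Schwarz
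inequality gives
\begin{equation*}
 \frac1N\int_0^Nf(\gamma)\,d\gamma\geq\frac{\sigma^2}{\sigma^2+\sigma}>\frac13.
\end{equation*}
Since $f$ is continuous, there is a real trigonometric polynomial
$\sum_{|h|\leq H}c_he(h\gamma/N)\leq f(\gamma)$ with $c_0>\frac3{10}$.

Apply Lemma \ref{lebohr} with $\Phi$ the identity and $\Gamma=Y$. Here we take $\rho$ so small that
$|V^+(y)|<\eps$ for $y\in Y$, where $V^+(y)$ is the enlargement of $U^*(\psi,y)$ from the previous proof. Choose
$\tau>0$ with $\tau\sum|c_h|<\frac1{20}$, let $F$ be the corresponding finite set, and put
\begin{equation*}
 \Delta=\{z\in\R:hz/N\bmod1\in F\text{ for some }0<|h|\leq H\}.
\end{equation*}
Let $K\subset\R\setminus\Delta$ be compact. For all large $X$ and all $z\in K$, Lemma \ref{lebohr}(b) gives
\begin{equation*}
 D_z(X):=\sum_{\ell\in\cB(X)}\Big(f(\ell z)-\frac14\Big)\geq0.
\end{equation*}
Take $X>N$ large, and choose $X'$ so that $\cL=\cB\cap(X,X']$ satisfies
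$\sum_{\ell\in\cL}1/\ell\in[\frac15,\frac14]$. By partial summation,
\begin{equation*}
 \sum_{\ell\in\cL}\frac{f(\ell z)-\frac14}{\ell}
 =\frac{D_z(X')}{X'}-\frac{D_z(X)}X+\int_X^{X'}\frac{D_z(t)}{t^2}\,dt\geq-\frac{\pi(X)}X>-\frac1{100}.
\end{equation*}
Let $\Psi$ be given by Lemma \ref{lelift} with $\psi_\ell=\psi$ for all $\ell\in\cL$. Part (b) of that lemma gives
$|U^*(\Psi,z)|>\frac12(\frac1{20}-\frac1{100})=\frac1{50}$ on $K$. The bound on $Y$ follows from \eqref{upper}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmred}]
If $E$ is empty, take $\psi\equiv\frac12$ and note that $|A'(p,\frac12,\gamma)|=1-1/p$. Otherwise write $E$ as an
increasing union of non-empty finite sets $Y_j$. Let $\Delta_j$ be given by Lemma \ref{leunif} for $Y_j$ and
$\eps=2^{-j-1}$. The sets
\begin{equation*}
 E_j=Y_j\cup\bigcup_{i\leq j}\big(\Delta_i\cap E\cap[-i,i]\big)
\end{equation*}
form an increasing sequence of finite subsets of $E$. Choose $\eta_j>0$ decreasing to $0$ such that distinct
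points of $E_{j+1}$ are more than $2\eta_j$ apart. Put
\begin{equation*}
 K_j=\{z\in[-j,j]:\dist(z,E_j)\geq\eta_j\}.
\end{equation*}

Every $z\notin E$ lies in infinitely many $K_j$. Indeed, otherwise for all large $j$ there is $y_j\in E_j$ with
$|z-y_j|<\eta_j$. Then $|y_j-y_{j+1}|<2\eta_j$, which forces $y_j=y_{j+1}$. So $z=y_j\in E$ for large $j$, a
contradiction.

Next we construct a block $\psi_j$ with
\begin{equation}\label{blockj}
 |U^*(\psi_j,y)|<2^{-j}\ \text{ on }Y_j,\qquad|U^*(\psi_j,z)|>\tfrac1{50}\ \text{ on }K_j.
\end{equation}
The set $K_j\cap\Delta_j$ is finite and disjoint from $E$. Suppose it has $n$ points. For each of them,
Corollary \ref{coramp} gives a block for which $|U^*|<2^{-j-1}/n$ on $Y_j$ and $|U^*|>\frac12$ at that point. By
continuity the second bound holds on an open neighborhood of the point. Removing these neighborhoods from $K_j$
leaves a compact set disjoint from $\Delta_j$, and Lemma \ref{leunif} gives a block for that set. The maximum of
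these $n+1$ blocks satisfies \eqref{blockj}.

Let $s_j$ be the size of the support of $\psi_j$. Choose primes $p_j$ growing so fast that Lemma \ref{ledil}
applies, that $(s_j+1)/p_j\to0$, and that the blocks $\psi_j^{[p_j]}$ have disjoint supports. Let $\psi$ be the
sum of these blocks. Then
\begin{equation*}
 W^*(\psi,\gamma)=\limsup_{j\to\infty}U^*(\psi_j^{[p_j]},\gamma).
\end{equation*}
For $\gamma\in E$ this set is null, by \eqref{blockj}, Lemma \ref{ledil} and the Borel--Cantelli lemma. For
$\gamma\notin E$ and every arc $I$, we have
\begin{equation*}
 |I\cap W^*(\psi,\gamma)|\geq\limsup_{j\to\infty}|I\cap U^*(\psi_j^{[p_j]},\gamma)|\geq\frac{|I|}{50}.
\end{equation*}
By the Lebesgue density theorem, $|W^*(\psi,\gamma)|=1$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}

In this section there is no coprimality condition. To separate $0$ from irrational shifts, we need a system
of intervals whose union becomes much smaller when it is moved out of the homogeneous position.

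\begin{theorem}\label{thmR}
For every $\eps\in(0,1)$ there exists $r\in\N$ with the following property. For every $w$ there are a squarefree
integer $N$ whose prime factors all exceed $w$, a set $D$ of divisors $d\geq2r$ of $N$, and integers $a_d$, such that
\begin{equation}\label{rogers}
 \PP\Big(\bigcup_{d\in D}\big(a_d+d\Z+(-r,r)\big)\Big)<\eps,\qquad
 \PP\Big(\bigcup_{d\in D}\big(d\Z+(-r,r)\big)\Big)>1-\eps.
\end{equation}
\end{theorem}

We will take $D$ to be the set of divisors with $k$ prime factors. The zero classes then cover the integers with
at least $k$ prime factors in $N$, and neighboring integers have this property almost independently. The classes
$a_d$ will lie in the set where another function $S$ is at least $k$. This function has the same distribution
as the number of prime factors, but it drops by at most $1$ from an integer to the next. The $a_d$ are defined by
attaching a separate prime to each of several consecutive offsets. This is a classical use of the Chinese
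remainder theorem, applied to inhomogeneous approximation in \cite[\S4]{JL}.

\begin{proof}
Choose $t>0$ such that a standard Gaussian exceeds $t$ with probability $\tau<\eps$. Then choose $r$ with
$(1-\tau)^{2r}<\eps$. Let $p_1<\dots<p_n$ be the primes in $(\max(w,2r),X]$, where $X$ is large. Put
\begin{equation*}
 N=p_1\cdots p_n,\qquad L=\sum_{i=1}^n\frac1{p_i},\qquad k=\lceil L+t\sqrt L\,\rceil,\qquad
 \omega(u)=\#\{i:p_i\mid u\}.
\end{equation*}
Let $D$ consist of the products $d=p_{i_1}\cdots p_{i_k}$ with $i_1<\dots<i_k$. For such a $d$, choose $a_d$ with
\begin{equation}\label{stair}
 a_d+j-1\equiv0\pmod{p_{i_j}},\qquad j=1,\dots,k.
\end{equation}
Define $T_i:\Z\to\Z$ by $T_i(v)=v+1$ if $p_i\mid v$, and $T_i(v)=v$ otherwise. Each $T_i$ is non-decreasing and
satisfies $T_i(v)\geq v$. For $u\in\Z$ put
\begin{equation*}
 u_0=u,\qquad u_i=T_i(u_{i-1}),\qquad S(u)=u_n-u.
\end{equation*}

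{\bf Claim 1:} $S$ is $N$-periodic and has the same distribution as $\omega$.

By induction, the first $i-1$ increments depend only on $u$ modulo $p_1\cdots p_{i-1}$. Given this residue, we have
$p_i\mid u_{i-1}$ for exactly one class of $u$ modulo $p_i$. So for $u$ uniform modulo $N$, the increments
$u_i-u_{i-1}$ are independent Bernoulli variables with means $1/p_i$. The same is true of the indicators of the
events $p_i\mid u$.

{\bf Claim 2:} $S(u+j)\geq S(u)-j$ for $j\geq0$.

This holds because $u\mapsto u+S(u)$ is a composition of non-decreasing maps.

{\bf Claim 3:} If $u\equiv a_d\pmod d$ for some $d\in D$, then $S(u)\geq k$.

Put $i_0=0$. We show by induction that $u_{i_j}\geq u+j$, which is clear for $j=0$. If it holds for $j-1$, then
$u_{i_j-1}\geq u_{i_{j-1}}\geq u+j-1$. By monotonicity and \eqref{stair},
\begin{equation*}
 u_{i_j}\geq T_{i_j}(u+j-1)=u+j.
\end{equation*}
Thus $u_n\geq u_{i_k}\geq u+k$, as claimed.

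Translate both sets in \eqref{rogers} by $r$ and divide them into unit intervals. By Claims 1--3, the first density
is at most
\begin{equation*}
 \PP(S\geq k-2r)=\PP(\omega\geq k-2r).
\end{equation*}
The second density equals
\begin{equation*}
 \PP\big(\omega(u-j)\geq k\text{ for some }0\leq j<2r\big).
\end{equation*}
The vector $(\omega(u-j))_{0\leq j<2r}$ is a sum of independent, uniformly bounded vectors, one for each $p_i$.
Since $p_i>2r$, the coordinates of the $i$-th vector have mean $1/p_i$, variance $1/p_i-1/p_i^2$ and mutual
covariances $-1/p_i^2$. As $X\to\infty$ we have $L\to\infty$, while $\sum p_i^{-2}$ stays bounded. By the central
limit theorem, the variables $(\omega(u-j)-L)/\sqrt L$ converge jointly to $2r$ independent standard Gaussians.
So the two displayed probabilities tend to $\tau$ and $1-(1-\tau)^{2r}$. This proves \eqref{rogers} for large $X$.
\end{proof}

Here and in \S5 we use the fact that, given finitely many non-zero vectors in a vector space over $\Q$, some
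linear functional vanishes at none of them.

\begin{proof}[\bf Proof of Theorem \ref{thmA}(ii)]
Let $Y=\{y_1,\dots,y_m\}\subset E$ and $z\notin E$. By Theorem \ref{thmred}, it suffices to separate $z$ from $Y$.
By Lemma \ref{letrans}, it suffices to find blocks and normalized maps for which $|V(z)|\geq\frac12$ and all
$|V(y_i)|$ are as small as we like.

{\bf Case 1:} $z$ is rational.

We may assume $z=0$. Since $E$ is $G$-invariant, all $y_i$ are irrational. Choose $\Q$-linear maps
$\Phi_0,\Lambda:\R\to\Q$ with
\begin{equation}\label{maps}
 \Phi_0(1)=1,\qquad\Lambda(1)=0,\qquad\Lambda(y_i)\neq0\quad(1\leq i\leq m).
\end{equation}
Replacing each $y_i$ by a positive integer multiple, we may assume that $\Phi_0(y_i)$ and $\Lambda(y_i)$ are
integers. Let $\eps<\frac12$, and apply Theorem \ref{thmR} with $w=\max_i|\Lambda(y_i)|$. For $d\in D$, let
$\psi_d$ be the block with the single non-zero value $\psi_d(N/d)=r/d$, and let
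\begin{equation*}
 \Phi_d=\Phi_0+\frac{a_d}{d}\Lambda.
\end{equation*}
In the variable $Nx\in\R/N\Z$, the set $V(\gamma)=\bigcup_dU(\psi_d,\Phi_d(\gamma))$ becomes
\begin{equation*}
 \bigcup_{d\in D}\big(d\,\Phi_d(\gamma)+d\Z+(-r,r)\big).
\end{equation*}
For $\gamma=0$ this is the second set in \eqref{rogers}, so $|V(0)|>1-\eps$. For $\gamma=y_i$ it is
$\bigcup_d(ha_d+d\Z+(-r,r))$, where $h=\Lambda(y_i)$. Since $(h,N)=1$, multiplication by $h$ permutes $d\Z/N\Z$.
Hence this set is contained in the image of the first set in \eqref{rogers} under multiplication by $h$ on
$\R/N\Z$. That map increases measure by a factor at most $|h|$. Therefore $|V(y_i)|<w\eps$, where $w$ does not
depend on $\eps$.

{\bf Case 2:} $z$ is irrational.

We use a finite version of the construction of sets with prescribed projections; compare \cite{Fa}. Since $z$
is irrational and is not in the $G$-orbit of $y_i$, we have $z\notin\Q+\Q y_i$. So there is a $\Q$-linear map
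$\Lambda_i:\R\to\Q$ with $\Lambda_i(1)=\Lambda_i(y_i)=0$ and $\Lambda_i(z)=1$. Let $M\geq2$ be an integer. For
$s\in\{0,\dots,M-1\}^m$, put
\begin{equation*}
 \Phi_s(\gamma)=\gamma+\sum_{i=1}^m\frac{s_i}{M^i}\Lambda_i(\gamma),
\end{equation*}
and let $\psi_s$ be the block with the single non-zero value $\psi_s(1)=M^{-m}$. Then $V(\gamma)$ is the union of
the arcs of radius $M^{-m}$ centered at the points $\Phi_s(\gamma)$. For $\gamma=z$ these points are $z+jM^{-m}$
with $0\leq j<M^m$, so $V(z)=\T$. The point $\Phi_s(y_i)$ does not depend on $s_i$, so it takes at most $M^{m-1}$
values. Thus $|V(y_i)|\leq2/M$, and $M$ is arbitrary.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corC}]
Let $\gamma$ be irrational. Theorem \ref{thmA}(ii) with $E=\Q^\times\gamma+\Q$ gives $\psi_1$, and with $E=\Q$ it
gives $\psi_2$. The assertions about $\cC$ follow from \cite[Theorem 2]{KM}, since $|W(\psi_1,0)|=1$ and
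$|W(\psi_2,0)|=0$.

Let $\gamma$ be rational, with denominator $b\in\N$. By Theorem \ref{thmA}(i) and \cite[Theorem 2]{KM}, the set
$W(\psi,\gamma)$ is null if and only if $\cC(\psi)<\infty$. It remains to see that its measure is $0$ or $1$, and we
recall Cassels' argument. If $\psi(q)\geq1$ infinitely often, then $W(\psi,\gamma)=\T$. Otherwise the radii
$\psi(q)/q$ tend to $0$. In that case multiplying them by a constant does not change the measure of the limsup
set \cite[Lemma 9]{Ca2}. So $\bigcup_{c\in\N}W(c\psi,\gamma)$ has measure $|W(\psi,\gamma)|$. This union is mapped
into itself by the ergodic map $x\mapsto(b+1)x$, and hence has measure $0$ or $1$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}

In the coprime setting Lemma \ref{letrans} allows only one normalized map, so different blocks are needed. We will
move all the shifts to integers. For squarefree $N$, $d\mid N$ and $c\in\Z$, let
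\begin{equation*}
 X_N(d,c)=\{u\in\Z:(u-cd,N)=d\}.
\end{equation*}
This set consists of multiples of $d$ and has density $\varphi(N/d)/N$. For a set $D$ of divisors of $N$, let
$\psi_{N,D}$ be the block with $\psi_{N,D}(N/d)=1/(2d)$ for $d\in D$, and zero elsewhere. For $q=N/d$ and
$\gamma=c$, inequality \eqref{basic} reads $|Nx-u|<\frac12$ with $u=d(a+c)$. Moreover, $(a,N/d)=1$ if and only if
$u\in X_N(d,c)$. Therefore
\begin{equation}\label{dict}
 |U'(\psi_{N,D},c)|=\PP\Big(\bigcup_{d\in D}X_N(d,c)\Big).
\end{equation}

The next estimate is a version of the one behind the counterexample of He and Liao \cite[\S2]{HL}. We include a
short proof. Write $L(P)=\sum_{p\mid P}1/p$.

\begin{lemma}\label{leHL}
If $P>1$ is squarefree and $(c,P)=1$, then $\PP\big(\bigcup_{d\mid P}X_P(d,c)\big)\leq12/L(P)$.
\end{lemma}
\begin{proof}
Put $L=L(P)$, and let $\omega(u)$ be the number of primes dividing $(u,P)$. Define a measure on $\Z/P\Z$ by
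$\nu(B)=\sum_{d\mid P}\PP(B\cap X_P(d,c))$. Membership in $X_P(d,c)$ means that $u\equiv0$ modulo each $p\mid d$, and
that $u$ avoids the non-zero class $cd$ modulo each $p\mid P/d$. Hence
\begin{equation*}
 \int t^{\omega}\,d\nu=\sum_{d\mid P}\ \prod_{p\mid d}\frac tp\prod_{p\mid P/d}\frac{t+p-2}{p}
 =\prod_{p\mid P}\Big(1-\frac2p+\frac{2t}p\Big).
\end{equation*}
So $\nu$ is a probability measure, under which $\omega$ has mean $2L$ and variance at most $2L$. Under $\PP$, it has
mean $L$ and variance at most $L$. By Chebyshev's inequality, the density of the union is at most
\begin{equation*}
 \PP(\omega\geq3L/2)+\nu(\omega<3L/2)\leq\frac4L+\frac8L.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmB}(ii)]
Let $Y=\{y_1,\dots,y_m\}\subset E$ and $z\notin E$. By Theorem \ref{thmred}, it suffices to separate $z$ from $Y$.
The resulting $\psi$ has $|W'(\psi,0)|=1$, so it satisfies \eqref{DSsum} by the Borel--Cantelli lemma.

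{\bf Case 1:} $z$ is zero or irrational.

None of $1,y_1,\dots,y_m$ lies in $\Q z$. So there is a normalized $\Phi:\R\to\Q$ with $\Phi(z)=0$ and all
$\Phi(y_i)\neq0$. Replacing the $y_i$ by rational multiples, we may assume that all $\Phi(y_i)=1$. Let $P>1$ be
squarefree and let $D$ be the set of all its divisors. By \eqref{dict} and Lemma \ref{leHL},
\begin{equation*}
 |U'(\psi_{P,D},0)|=1,\qquad|U'(\psi_{P,D},1)|\leq12/L(P).
\end{equation*}
Since $L(P)$ can be arbitrarily large, Lemma \ref{letrans} separates $z$ from $Y$.

{\bf Case 2:} $z$ is a non-zero rational.

We may assume $z=1$. All $y_i$ are irrational. Now every normalized map fixes $z$, and Lemma \ref{leHL} applies to $z$
as well as to the other shifts. To distinguish them we attach an additional modulus $R_i$ to each $y_i$, and
move $y_i$ to a multiple of $R_i$. At that shift, coprimality to $R_i$ removes the same residues for every $d$.
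At the shift $1$ it removes residues that vary with $d$, and this destroys the overlaps.

Choose $\Phi_0$ and $\Lambda$ as in \eqref{maps}. As before, we may assume that $\Phi_0(y_i)$ and $\Lambda(y_i)$ are
integers. Let $\eps>0$. Choose positive numbers $L_m,L_{m-1},\dots,L_1$, in this order, such that
\begin{equation}\label{Li}
 \frac{12}{L_i}\leq\eps\prod_{j>i}\frac{\kappa_j}2,\qquad\text{where }\kappa_j=\exp(-3(L_j+1)).
\end{equation}
Then choose squarefree numbers $P_1,R_1,P_2,R_2,\dots,P_m,R_m$, in this order, as follows. The prime factors of each
number exceed $\max_i|\Lambda(y_i)|$, and are congruent to $1$ modulo the product of the numbers chosen before it.
In addition,
\begin{equation}\label{PR}
 L_i\leq L(P_i)\leq L_i+1,\qquad\frac{\kappa_i}2\leq\theta_i:=\frac{\varphi(R_i)}{R_i}\leq\kappa_i.
\end{equation}
This is possible, adding one prime at a time, because $\sum1/p$ diverges over the primes congruent to $1$ modulo any
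given integer. The $2m$ numbers are pairwise coprime. Put
\begin{equation*}
 N_i=P_1R_1\cdots P_iR_i,\qquad\Theta_i=\theta_1\cdots\theta_i,\qquad N=N_m,\qquad\Theta=\Theta_m,
\end{equation*}
with $N_0=\Theta_0=1$. Let $D$ be the set of divisors of $P_1\cdots P_m$, and let $\psi=\psi_{N,D}$. Write each
$d\in D$ as $d_1\cdots d_m$ with $d_i\mid P_i$. For $0\leq i\leq m$, the construction gives
\begin{equation}\label{cong}
 d\equiv d_1\cdots d_i\pmod{N_i}
\end{equation}
and
\begin{equation}\label{mass}
 \sum_{v\mid P_1\cdots P_i}\frac{\varphi(N_i/v)}{N_i}=\Theta_i.
\end{equation}
Each $\Lambda(y_i)$ is coprime to $N$. By the Chinese remainder theorem there is an integer $t$ such that the
normalized map $\Phi=\Phi_0+t\Lambda$ and the integers $c_i=\Phi(y_i)$ satisfy
\begin{equation}\label{ci}
 c_i\equiv1\pmod{P_i},\qquad c_i\equiv0\pmod{R_i}\qquad(1\leq i\leq m).
\end{equation}

{\bf Claim 4:} $|U'(\psi,c_i)|\leq\eps\Theta$ for every $i$.

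Let $u\in X_N(d,c_i)$, and put $v=d_1\cdots d_{i-1}$. By \eqref{cong} and \eqref{ci},
\begin{equation*}
 u\in X_{N_{i-1}}(v,c_i),\qquad u\in\bigcup_{b\mid P_i}X_{P_i}(b,v),\qquad(u,R_i)=1.
\end{equation*}
These three conditions depend on $d$ only through $v$. They have coprime moduli, so they are independent. Since
$(v,P_i)=1$, Lemma \ref{leHL} bounds the density of the second by $12/L_i$. Summing over $v$, and using
\eqref{dict}, \eqref{mass}, \eqref{Li} and \eqref{PR}, we obtain
\begin{equation*}
 |U'(\psi,c_i)|\leq\Theta_{i-1}\cdot\frac{12}{L_i}\cdot\theta_i\leq\eps\Theta.
\end{equation*}

{\bf Claim 5:} $|U'(\psi,1)|\geq\Theta/(m+1)$.

Write $X_d=X_N(d,1)$. By \eqref{mass}, $\sum_{d\in D}\PP(X_d)=\Theta$. Let $d\neq d'$, let $i$ be the first index with
$d_i\neq d_i'$, and put $v=d_1\cdots d_{i-1}$. Suppose $u\in X_d\cap X_{d'}$. Then $u\in X_{N_{i-1}}(v,1)$, and $u$ is
divisible by $[d_j,d_j']$ for each $j\geq i$.

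Now let $j\geq i$ and $p\mid R_j$. The positive integers $d_1\cdots d_j$ and $d_1'\cdots d_j'$ are distinct, and are at
most $P_1\cdots P_j<p$. By \eqref{cong} it follows that $d\not\equiv d'\pmod p$. So $u$ avoids two distinct classes
modulo $p$. As $1-2/p\leq(1-1/p)^2$, we get
\begin{equation*}
 \PP(X_d\cap X_{d'})\leq\frac{\varphi(N_{i-1}/v)}{N_{i-1}}\prod_{j\geq i}\frac{\theta_j^2}{[d_j,d_j']}.
\end{equation*}
By \eqref{PR},
\begin{equation*}
 \sum_{d_j,d_j'\mid P_j}\frac1{[d_j,d_j']}=\prod_{p\mid P_j}\Big(1+\frac3p\Big)\leq\frac1{\kappa_j}\leq\frac1{\theta_j}.
\end{equation*}
Hence the pairs $(d,d')$ with a given value of $i$ contribute at most $\Theta_{i-1}\prod_{j\geq i}\theta_j=\Theta$.
Including the diagonal, we have $\sum_{d,d'}\PP(X_d\cap X_{d'})\leq(m+1)\Theta$. The Cauchy--Schwarz inequality gives
\begin{equation*}
 \PP\Big(\bigcup_{d\in D}X_d\Big)\geq\frac{\Theta^2}{(m+1)\Theta},
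\end{equation*}
and Claim 5 follows from \eqref{dict}.

Finally, apply Lemma \ref{letrans} to $\psi$ and $\Phi$, with $\Gamma=Y\cup\{1\}$ and $\eta$ small enough. Since
$\Phi(1)=1$ and $\Phi(y_i)=c_i$, we obtain a block $\Psi$ with
\begin{equation*}
 |U'(\Psi,y_i)|\leq2\eps\Theta\quad(1\leq i\leq m),\qquad|U'(\Psi,1)|\geq\frac{\Theta}{20(m+1)}.
\end{equation*}
As $\eps$ is arbitrary, $1$ can be separated from $Y$.
\end{proof}

\end{document}
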